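\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\pH}{{}^{p}\!H}

\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}

\begin{document}

\centerline{\bf Independence of $\ell$ for cohomology jump loci}
\smallskip
\centerline{\bf of local systems on curves over finite fields}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Let $C$ be a smooth projective curve of genus at least two over a finite field, and let $K$ be a pure complex on a power of $C$. Twisting $K$ by external products of an irreducible $\ell$-adic local system of rank $n$ and its dual defines cohomology jump loci in the spaces of such local systems. We prove that the dimension of these loci at an arithmetic point does not change on passing to $\ell'$-adic companions. This holds for every $n$ and all odd primes $\ell,\ell'$ different from the characteristic. We also show that all components have even dimension and that only finitely many of them are points. As a consequence, the rank of the cup product action of $H^1(C,\End\,\sigma)$ is independent of $\ell$.
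\end{abstract}

\bigskip
By Lafforgue's theorem [L], an irreducible $\ell$-adic local system $\sigma$ on a curve over a finite field has an $\ell'$-adic companion $\sigma'$ with the same Frobenius traces. Purity and the trace formula show that many Betti numbers attached to $\sigma$ and $\sigma'$ agree. Deformations are harder to compare, because the companions of points close to $\sigma$ need not be close to $\sigma'$. Moreover the equations of a deformation problem are given by cup products, and the trace formula does not compute the rank of a cup product. This is the difficulty behind the hypothesis of cohomological rigidity, rather than rigidity, in the theorem of Esnault and Groechenig [EG]. Here we solve the comparison problem for cohomology jump loci of local systems on curves, in every rank.

\medskip
Let $C$ be a smooth projective geometrically connected curve of genus $g\geq 2$ over a finite field $\kappa$ of characteristic $p$. The irreducible rank $n$ local systems on $C_{\overline\kappa}$ are the closed points of a regular scheme $M$, which is a disjoint union of open subsets of deformation spaces. It has dimension $2N$, where
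$$N=n^2(g-1)+1 .$$
For a complex $K$ on $C^{a+b}$ and an integer $h$, put
$$H(K,\tau)=H^\bullet\bigl(C^{a+b}_{\overline\kappa},\,K\otimes(\tau^{\boxtimes a}\boxtimes\tau^{\vee\boxtimes b})\bigr),\qquad
\Sigma_h(K)=\{\tau\in M\mid \dim H(K,\tau)\geq h\}.$$
The set $\Sigma_h(K)$ is Zariski closed. For $h=\dim H(K,\sigma)$ it is, near $\sigma$, the locus where all Betti numbers are the same as at $\sigma$.

\bigskip
{\bf Main Theorem}. {\it Let $\ell,\ell'$ be odd primes different from $p$. Let $K$ be a pure $\ell$-adic complex on $C^{a+b}$, and let $\sigma$ be a geometrically irreducible $\ell$-adic local system of rank $n$ on $C$. Let $K'$ and $\sigma'$ be $\ell'$-adic companions, with $K'$ pure. Then for every $h$
$$\dim_\sigma\Sigma_h(K)\ =\ \dim_{\sigma'}\Sigma_h(K').$$
Every irreducible component of $\Sigma_h(K)$ has even dimension, and $\Sigma_h(K)$ has only finitely many isolated points in the whole of $M$.}

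\medskip
The last assertion is not a noetherian property, since $M$ has infinitely many components. On tangent spaces the theorem has the following form.

\medskip
{\bf Corollary}. {\it The space of classes in $H^1(C_{\overline\kappa},\End\,\sigma)$ which act by zero on $H(K,\sigma)$ has even dimension, and this dimension is the same for $(K',\sigma')$.}

\medskip
For example, $K$ may be the direct image of the constant sheaf on any smooth projective variety mapping to $C^{a+b}$. Consider two finite maps $f_1,f_2\colon D\to C$ of curves, and suppose that $f_1^*\sigma\cong f_2^*\sigma$ is geometrically irreducible. With $K=(f_1,f_2)_*\overline\Q_\ell$ and $a=b=1$, the theorem says that the dimension at $\sigma$ of the locus $f_1^*\tau\cong f_2^*\tau$ is independent of $\ell$.

\medskip
In rank one, jump loci can be studied on the Jacobian, and their theory is well developed [KW], [W], [BSS], [EK1], [CS], [Li]. There, independence of $\ell$ can be read off from Weissauer's theorem [W] that a simple perverse sheaf of Euler characteristic zero is invariant under an abelian subvariety. In higher rank, Esnault and Kerz [EK2] study the density of arithmetic points in Frobenius stable loci, and Tran [T] treats rank two jump loci over the complex numbers. We know of no earlier comparison of the dimensions for different $\ell$ when $n\geq 2$. Our theorem concerns local systems on curves. It does not decide whether companions of rigid local systems on varieties of higher dimension are rigid.

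\medskip
The proof takes place on the stack $\Bun$ of rank $n$ bundles on $C$. To a pure perverse sheaf $P$ on $\Bun$ and an arithmetic point $\tau$ we attach a Laurent polynomial $\Phi_\tau(P)$, using the averaging functor of Frenkel, Gaitsgory and Vilonen [FGV]. It depends only on trace functions. Theorem 1 shows that its order of vanishing at $-1$ is the codimension at $\tau$ of a closed subset of $M$, the spectrum of $P$. Finally, each jump locus is locally a finite union of such spectra.

\medskip
Several steps adapt known arguments. The coherent families are those of Gabber and Loeser [GL], and as in [W] we use that their supports are Frobenius stable. Jump loci are turned into supports by tensor constructions, as in [KW]. The use of hard Lefschetz for codimension bounds comes from [BSS]; we combine it with Macdonald's relations [Ma]. Proposition 2 is a rank $n$ version of the argument in the appendix of [FGV], and is related to Lysenko's Rankin--Selberg computation [Ly]. We also need the strong density conjecture of [EK2] on the irreducible locus for $C$. A proof is included in the appendix, and it is the only place where $\ell\neq2$ is used.

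\bigskip
{\it Conventions}. Write $\Lambda=\overline\Q_\ell$. We identify $\Lambda$ and $\overline\Q_{\ell'}$ with $\mathbb C$, and weights refer to these identifications. Sheaves are Weil sheaves, and cohomology is taken over $k=\overline\kappa$. After a twist, pure complexes have integral weight. We replace $\kappa$ by a finite extension whenever convenient. Let $q=\#\kappa$, let $\kappa_\nu$ be the extension of degree $\nu$, and let $t_L$ be the trace function of a complex $L$ on $\kappa_\nu$-points. Two complexes are {\it companions} if their trace functions agree for all $\nu$. The symbol $\doteq$ means equality up to a factor $\pm u^\nu$, where the sign and $u\in\Lambda^*$ are independent of $\nu$.

An irreducible local system on $C_k$ is {\it arithmetic} if a power of the Frobenius $\varphi$ fixes its isomorphism class. It then has a Weil structure which is pure of weight zero, and it has companions [L].

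Quasi-compact open substacks of $\Bun$ have the form $[X/GL_r]$ with $X$ a scheme, and the results of [BBD] apply after pullback to $X$. On such a stack every simple perverse sheaf is pure and has a simple perverse companion of the same weight ([L], [Dr], and [Z] for stacks). Hence, if two pure complexes of the same weight are companions, their simple constituents correspond in each perverse degree. The trace functions of finitely many geometrically simple, geometrically distinct perverse sheaves are linearly independent for all large $\nu$, by the orthogonality relations that follow from [D1].

For a mixed complex $V$ on $\mathrm{Spec}\,\kappa$ put
$$w_V(t)=\sum_i(-1)^i\sum_\alpha t^{\,\mathrm{weight}(\alpha)},$$
where $\alpha$ runs over the Frobenius eigenvalues on $H^i(V)$. This Laurent polynomial is determined by the traces for large $\nu$. If $V$ is pure and nonzero then $w_V\neq0$, so the trace of $V$ is nonzero for infinitely many $\nu$.

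\bigskip
{\it Spaces of local systems}. Let $\pi=\pi_1(C_k)$, with a rational base point. Let $\mathfrak o$ be the ring of integers of a large finite extension of $\Q_\ell$. An $n$-dimensional determinant of $\pi$ over the residue field of $\mathfrak o$ has a universal deformation ring $R$, which is complete, local and noetherian [Ch]. The closed points of $\mathrm{Spec}(R\otimes_{\mathfrak o}\Lambda)$ are the semisimple local systems with the given reduction. We let $M$ be the disjoint union of the irreducible loci of these schemes.

The completion of $M$ at $\tau$ is the formal deformation space of $\tau$. It is smooth, with tangent space $H^1(C_k,\End\,\tau)$ of dimension $2N$. Let $M_\sigma$ denote the connected component containing $\sigma$. It is irreducible.

For any constructible complex $L$ on $C^{a+b}$, the groups $H(L,\tau)$ are the cohomology of the derived fibers $\F_\tau$ of a perfect complex $\F$, defined \'etale locally on $M$. Indeed, the universal Cayley--Hamilton algebra $\mathcal E$ is a finite $R$-module with a continuous action of $\pi$ [WE], and it is an Azumaya algebra on the irreducible locus [Ch]. Take cohomology with coefficients in the external products of $\mathcal E$ and its dual. This is coherent and commutes with base change on $M$, as in [GL, app.~A]. Then apply Morita equivalence on an \'etale cover which splits $\mathcal E$.

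The complex $\F$ is well defined up to a line bundle, and its completion at $\tau$ is computed by the universal deformation of $\tau$. If $L$ is equivariant for a subgroup of $S_a\times S_b$, we may also take invariants. We call all these complexes {\it families}. If $L$ is defined over $\kappa$, the support of $\F$ is $\varphi$-stable. For a component $Z$ of the support, let $\chi_Z(\F)$ be the alternating sum of the lengths of the cohomology of $\F$ at the generic point of $Z$.

\begin{Proposition}\label{dense}
Let $Z$ be a closed subset of $M_\sigma$ which is stable under a power of $\varphi$. Then the arithmetic points are Zariski dense in $Z$.
\end{Proposition}

This is proved in the appendix.

\begin{Lemma}\label{weights}
Let $\F$ be the family of a mixed complex, and let $\tau$ be an arithmetic point at which its support has codimension $c$. Then
$$w_{\F_\tau}(t)=(1-t^{-1})^c\,u(t),\qquad u(1)=\sum_Z e_\tau(Z)\,\chi_Z(\F),$$
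for a Laurent polynomial $u$. Here $Z$ runs over the components of codimension $c$ through $\tau$, and $e_\tau(Z)>0$ is the multiplicity of $Z$ at $\tau$.

If $\F_\tau$ is pure, the locus where the Betti numbers equal those at $\tau$ is smooth at $\tau$. Its tangent space consists of the classes in $H^1(C_k,\End\,\tau)$ which act by zero on $H^\bullet(\F_\tau)$.
\end{Lemma}

{\it Proof}. Let $(\hat R,\m)$ be the completed local ring at $\tau$. By [D1], the space $\m/\m^2$ is pure of weight $-1$. Represent $\F$ over $\hat R$ by a minimal free complex. A homotopy equivalence between minimal complexes is an isomorphism, so $\varphi$ acts on this complex by a semilinear automorphism.

Decompose modulo each power of $\m$ into generalized eigenspaces, and group these by weight. This presents $\hat R$ as the completion of a polynomial ring in $2N$ variables of weight $-1$. It presents the minimal complex as the completion of a complex of graded free modules. The alternating sum of the Hilbert series of its cohomology is therefore $w_{\F_\tau}(t)/(1-t^{-1})^{2N}$. The Hilbert series of a graded module has a pole at $t=1$ whose order is the dimension and whose leading coefficient is the multiplicity. The first assertion now follows from the associativity formula for multiplicities.

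If $\F_\tau$ is pure, the generators in degree $i$ have weight $i+\mathrm{const}$. So the entries of the differentials are linear forms. The locus in question is their common zero set, and the linear part of the differential is the cup product. \qed

\bigskip
{\it Hecke functors}. Let $\Bun^e$ be the component of bundles of degree $e$. Put $m=a+b$, and let $\mathcal H$ be the stack of chains
$$E_0\supset E_1\supset\dots\supset E_a\subset\dots\subset E_m$$
in which each step has colength one. Let $x\colon\mathcal H\to C^m$ record the supports of the steps, and let $h_0,h_m$ record the two ends. Both $(x,h_0)$ and $(x,h_m)$ are smooth and proper. Put
$$H^{a,b}(P)=(x,h_m)_*\,h_0^*P\,[mn].$$
This complex on $C^m\times\Bun$ is $S_a\times S_b$-equivariant. The reason is that the map which remembers only $x,E_0,E_a,E_m$ is small and birational onto its image [Lau], so the direct image of the constant sheaf is an intersection complex.

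Let $pr$ be the projection to $\Bun$. For $\Gamma\subseteq S_a\times S_b$, a $\Gamma$-equivariant complex $L$ on $C^m$, and a local system $\tau$, define
$$L\star P=pr_*\bigl(L\otimes H^{a,b}(P)\bigr)^\Gamma,\qquad
\Av^d_\tau(P)=pr_*\bigl(\tau^{\boxtimes d}\otimes H^{0,d}(P)\bigr)^{S_d}.$$
These are direct summands of proper direct images of smooth pullbacks. So they are pure if $L$, $\tau$ and $P$ are pure. As $\tau$ varies, the stalks of $\Av^d_\tau(P)$ at a fixed bundle form a family.

We also use the Whittaker complex $W$. Consider the stack of bundles with a full flag and isomorphisms of its graded pieces with $\Omega^{n-1},\dots,\Omega,\mathcal O$, taken up to a common scalar. The sum of the extension classes maps this stack to $\mathbb A^1$. Then $W$ is the direct image with compact supports on $\Bun$ of the pullback of the Artin--Schreier sheaf. It is a mixed complex on one component $\Bun^{e_0}$.

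\medskip
We quote three facts. In the first two, $\tau$ is an arithmetic point of $M$.

\smallskip
(F1) There is a cuspidal perverse Hecke eigensheaf $A_\tau$ on $\Bun$ which is geometrically simple on each component [FGV]. We normalize it so that modifications $E'\supset E$ have eigenvalue $\tau$ and modifications $E'\subset E$ have eigenvalue $\tau^\vee$. Its trace function $f_\tau$ is the unramified cusp form attached to $\tau$. By cuspidality, its stalks on $\Bun^e$ vanish outside a quasi-compact open $U^e$ which does not depend on $\tau$.

\smallskip
(F2) For large $e$ there is an open subset of $\Bun^e$, meeting the support of every $A_\tau$, such that for $E$ in this subset
$$\chi\bigl(\Av_\tau^{e-e_0}(W)_E\bigr)=\pm\, h^0(E\otimes\Omega^{1-n})\cdot\chi\bigl((A_\tau)_E\bigr).$$
The sign is independent of $\tau$, and $h^0>0$. This follows from the construction in [FGV]. There the pullback of $A_\tau$ to the stack of pairs $(E,\,s\colon\Omega^{n-1}\hookrightarrow E)$ is given by the Whittaker expansion, and summing it over the projective space of all $s$ gives the stalk of $\Av_\tau^{e-e_0}(W)$.

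\smallskip
(G) Fix $e$. For all schemes $S$ of finite type there are Serre subcategories of {\it degenerate} perverse sheaves on $S\times\Bun$ with the following properties [G1, \S2]. Complexes with degenerate perverse cohomology are stable under tensor products with complexes on $S$, and under direct images in $S$. For perverse $P$ and $i\neq0$, the sheaf $\pH^i(H^{0,d}(P))$ is degenerate. No nonzero cuspidal perverse sheaf on $\Bun^e$ is degenerate. In [G1] the direction of the modifications is fixed and $e$ is large. These restrictions are removed by dualizing the bundles and twisting them by a line bundle.

\bigskip
{\it The averaging transform}. For functions on $\Bun^e(\kappa_\nu)$, one of them finitely supported, put $\langle f,f'\rangle_e=\sum_E f(E)f'(E)/\#\mathrm{Aut}(E)$.

\begin{Proposition}\label{average}
Let $P$ be a pure complex on $\Bun^e$, let $\tau$ be arithmetic, and let $d\geq2N$. Then every geometric simple constituent of $\Av^d_\tau(P)$ is $A_\tau$. The multiplicity spaces form a pure complex
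$$\Psi^d_\tau(P)=\bigoplus_j\Hom\bigl(A_\tau,\pH^j\Av^d_\tau(P)\bigr)[-j]$$
on $\mathrm{Spec}\,\kappa$, whose trace for large $\nu$ is
\begin{equation}\label{trace}
t_{\Psi^d_\tau(P)}\ \doteq\ \eta_\nu\cdot\frac{q^{\nu(d-N+1)}-1}{q^\nu-1}\cdot
\frac{\langle t_P,f_{\tau^\vee}\rangle_e}{\langle f_\tau,f_{\tau^\vee}\rangle_e}.
\end{equation}
Here $\eta_\nu=\det\bigl(1-\varphi^\nu\mid H^1(C_k,\End\,\tau)\bigr)\neq0$.
\end{Proposition}

{\it Proof}. On functions, $\Av^d_\tau$ is a spherical Hecke operator. Its transpose acts on an eigenform with parameter $\rho$ by the coefficient of $T^d$ in $L(\tau\otimes\rho,T)$, up to a normalizing factor $\pm u^\nu$. This is the Satake isomorphism combined with the Cauchy identity; see [Lau] and the appendix of [FGV].

By [L], the parameter of any unramified automorphic eigenform is a semisimple Weil sheaf $\rho$ of rank $n$. If $\rho$ is not geometrically isomorphic to $\tau^\vee$, then $L(\tau\otimes\rho,T)$ is a polynomial of degree $2N-2$, and the coefficient vanishes. In the remaining case the form is cuspidal. By multiplicity one, it is then proportional to $f_{\tau^\vee}$ on each component.

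Let $f$ be finitely supported on $\Bun^e(\kappa_\nu)$ with $\langle f,f_{\tau^\vee}\rangle_e=0$. Then $\Av^d_\tau f$ is finitely supported and pairs to zero with every eigenform. So it vanishes, by the spectral decomposition [MW].

For large $\nu$ the form $f_\tau$ is nonzero on $\Bun^e$. Its complex conjugate is proportional to $f_{\tau^\vee}$ there, so $\langle f_\tau,f_{\tau^\vee}\rangle_e\neq0$. On $f_\tau$ the operator $\Av^d_\tau$ acts by the coefficient of $T^d$ in
$$L(\End\,\tau,T)=\frac{\det\bigl(1-T\varphi^\nu\mid H^1(C_k,\End\,\tau)\bigr)}{(1-T)(1-q^\nu T)}.$$
The space $H^1$ is symplectic of dimension $2N$ and pure of weight one. So, as for the zeta function of a curve of genus $N$, this coefficient is $\eta_\nu(q^{\nu(d-N+1)}-1)/(q^\nu-1)$.

It follows that the trace function of $\Av^d_\tau(P)$ is $f_\tau$ times the right side of (\ref{trace}). It does not matter that $t_P$ may have infinite support, since each value of the operator and the pairing with $f_{\tau^\vee}$ are finite sums.

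Now restrict to any quasi-compact open containing $U^{e+d}$. By linear independence of trace functions, the multiplicity complex of a simple constituent other than $A_\tau$ has trace zero for large $\nu$. This complex is pure, so it is zero. \qed

\medskip
In particular,
\begin{equation}\label{criterion}
\Psi^d_\tau(P)\neq0\quad\Longleftrightarrow\quad\langle t_P,f_{\tau^\vee}\rangle_e\neq0\ \text{ for infinitely many }\nu .
\end{equation}
So only the finitely many simple constituents of $P$ which meet $U^e$ can contribute.

\medskip
Let $\mathcal A=H^\bullet(C_k,\End\,\tau)$, and let $\omega\in\mathcal A^2$ be the class of a point times the identity. Then $\mathcal A=\Lambda\oplus\mathcal A^1\oplus\Lambda\omega$, and the product on $\mathcal A^1$ is a symplectic form. For $y\in\mathcal A$ put $[y]=\sum_i y^{(i)}\in\mathcal A^{\otimes d}$, where $y^{(i)}$ has $y$ in the $i$-th place. These classes are $S_d$-invariant, so they act on $\Av^d_\tau(P)$. The class $[\omega]$ acts as an ample class on $C^d$. Put
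$$\pi_d(t)=t^{-(d-N)}\bigl(1+t^2+\dots+t^{2(d-N)}\bigr).$$

\begin{Lemma}\label{lefschetz}
In proposition \ref{average}, assume that $P$ is perverse. Then for $j\geq0$ the class $[\omega]^j$ induces an isomorphism $\pH^{-j}\Av^d_\tau(P)\to\pH^{j}\Av^d_\tau(P)$ over $k$. The Poincar\'e polynomial of $\Psi^d_\tau(P)$ is $\Phi_\tau(P)\cdot\pi_d$, where $\Phi_\tau(P)\in\Z[t,t^{-1}]$ is independent of $d$ and invariant under $t\mapsto t^{-1}$. For companions one has $\Phi_{\tau'}(P')=\Phi_\tau(P)$.
\end{Lemma}

{\it Proof}. Put $Q_i=\pH^i(H^{0,d}(P))$. The spectral sequence with terms $\pH^s pr_*(\tau^{\boxtimes d}\otimes Q_i)^{S_d}$ converges to $\pH^{s+i}\Av^d_\tau(P)$, and it degenerates by purity. So all its terms are geometrically sums of copies of the cuspidal sheaf $A_\tau$. By (G), the terms with $i\neq0$ are degenerate, and hence zero. The first assertion is now the relative hard Lefschetz theorem for $pr$ and the pure perverse sheaf $\tau^{\boxtimes d}\otimes Q_0$.

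Let $\psi_d$ be the Poincar\'e polynomial of $\Psi^d_\tau(P)$. It is symmetric by the first assertion. By (\ref{trace}) and purity, $\psi_d\pi_{d+1}$ and $\psi_{d+1}\pi_d$ agree up to a signed monomial. Both are symmetric with nonnegative coefficients, so they are equal. The polynomials $\pi_d$ and $\pi_{d+1}$ are monic and coprime, which gives the second assertion.

Finally, $\Av^d_\tau(P)$ and $\Av^d_{\tau'}(P')$ are pure companions. So they have the same number of constituents in each perverse degree. \qed

\medskip
The next lemma is one of Macdonald's relations [Ma] for symmetric products.

\begin{Lemma}\label{macdonald}
Let $d\geq2N$, and let $T\subseteq\mathcal A^1$ be a subspace. If $j>d-\frac12\dim T$, then $[\omega]^j$ lies in the ideal of $(\mathcal A^{\otimes d})^{S_d}$ generated by the classes $[y]$ with $y\in T$.
\end{Lemma}

{\it Proof}. The space $T$ contains an isotropic subspace of dimension $s\geq\frac12\dim T$. Extend a basis $y_1,\dots,y_s$ of it to a symplectic basis $y_i,z_i$ of $\mathcal A^1$, with $y_iz_i=\omega$. Then $[y_i][z_i]-[\omega]=\sum_{u\neq v}y_i^{(u)}z_i^{(v)}$. We claim that
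$$[\omega]^{d+1-2s}\prod_{i=1}^s\bigl([y_i][z_i]-[\omega]\bigr)=0.$$
Each term of the expansion distributes $d+1$ factors over $d$ places, so two factors share a place. They are never $y_i$ and $z_i$ with the same index, so their product is zero. This proves the claim. Hence $[\omega]^{d+1-s}$ lies in the ideal. \qed

\bigskip
{\it The spectrum}. We can now express a codimension through trace functions.

\begin{Theorem}\label{spectrum}
Let $P$ be a pure perverse sheaf on $\Bun^e$, and let $\sigma$ be arithmetic. There is a closed subset $\mathcal S(P)\subseteq M_\sigma$, stable under a power of $\varphi$, whose arithmetic points are those $\tau$ with $\Phi_\tau(P)\neq0$. Its components have even dimension. If $\sigma\in\mathcal S(P)$, then
$$\mathrm{codim}_\sigma\,\mathcal S(P)\ =\ \mathrm{ord}_{t=-1}\,\Phi_\sigma(P).$$
\end{Theorem}

{\it Proof}. Choose $d\geq2N$ so large that (F2) applies in degree $e+d$. In the open set of (F2), choose a bundle $B$ at which the stalk of $A_\sigma$ is nonzero and lies in a single degree. The Euler characteristic of a family is constant on $M_\sigma$. So by (F2), the number $\epsilon=\chi((A_\tau)_B)$ is the same nonzero integer for all arithmetic $\tau\in M_\sigma$.

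Let $\F$ be the family with fibers $\Av^d_\tau(P)_B$, and let $\mathcal S(P)$ be its support in $M_\sigma$. For arithmetic $\tau$, proposition \ref{average} gives, up to a power of $t$,
\begin{equation}\label{factor}
w_{\F_\tau}(t)=\Phi_\tau(P)(-t)\cdot\pi_d(-t)\cdot w_{(A_\tau)_B}(t).
\end{equation}
At $t=1$ the product of the last two factors is $(-1)^{d-N}(d-N+1)\epsilon$. This is nonzero and independent of $\tau$. So $\Phi_\tau(P)\neq0$ implies $\F_\tau\neq0$. The converse is clear.

\smallskip
Let $Z$ be a component of $\mathcal S(P)$, of codimension $c$. We claim that $c$ is even, that $\chi_Z(\F)\neq0$, and that the sign of $\chi_Z(\F)$ depends only on $c$.

Write $U^{e+d}=[X/GL_r]$. By generic local acyclicity [D2], there is a finite stratification of $X$ by smooth connected strata $X_i$ such that the restriction of $H^{0,d}(P)$ to $C^d\times X_i$ is locally acyclic over $X_i$. Then $\Av^d_\tau(P)$ has lisse cohomology along each $X_i$, for every $\tau$. Choose a closed point $x_i$ in each stratum, and let $\F_i$ be the family of stalks at $x_i$.

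By proposition \ref{dense}, we can choose an arithmetic point $\tau\in Z$ with three properties: it is a smooth point of $Z$, it lies on no other component of $\mathcal S(P)$, and the Betti numbers of all $\F_i$ are constant on $Z$ near $\tau$.

Let $T\subseteq\mathcal A^1$ be the tangent space of $Z$ at $\tau$. The restriction of $\F_i$ to the reduced scheme $Z$ has locally free cohomology near $\tau$. So the connecting maps for the first order deformation of $\tau$ in a direction $y\in T$ vanish. These maps are the cup products with $[y]$. By lemma \ref{macdonald}, the class $[\omega]^j$ therefore acts by zero on the cohomology of every $(\F_i)_\tau$ as soon as $j>d-N+c/2$.

The complex $\Av^d_\tau(P)$ is geometrically a nonzero sum of shifts of $A_\tau$ on $X$. So one stratum $X_i$ is open and dense in the support of $A_\tau$. Along this stratum, ordinary and perverse cohomology of $\Av^d_\tau(P)$ agree up to a fixed shift. Lemma \ref{lefschetz} now shows that $\Psi^d_\tau(P)$ lies in degrees $|j|\leq d-N+c/2$. Hence all exponents of $\Phi_\tau(P)$ lie in $[-c/2,c/2]$.

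On the other hand, lemma \ref{weights} and (\ref{factor}) show that $(1+t)^c$ divides $\Phi_\tau(P)$. Since $\Phi_\tau(P)(1)>0$, it follows that $c$ is even and
$$\Phi_\tau(P)=\mu\cdot t^{-c/2}(1+t)^c\qquad\text{with }\mu>0.$$
Using lemma \ref{weights} at $\tau$ once more, we get
$$\chi_Z(\F)=(-1)^{c/2+d-N}\,\mu\,(d-N+1)\,\epsilon .$$
This proves the claim.

\smallskip
Finally apply lemma \ref{weights} at $\sigma$. By the claim, the terms of the sum for $u(1)$ are nonzero and have the same sign. So $w_{\F_\sigma}$ vanishes at $t=1$ to order exactly $\mathrm{codim}_\sigma\mathcal S(P)$. The theorem follows from (\ref{factor}). \qed

\begin{Lemma}\label{convolution}
Let $\Gamma\subseteq S_a\times S_b$ consist of pairs of even permutations. Let $L$ be a $\Gamma$-equivariant pure complex on $C^{a+b}$, and let $F$ be a pure complex on a component of $\Bun$. For arithmetic $\tau$, we have $\Psi^d_\tau(L\star F)\neq0$ if and only if $H(L,\tau)^\Gamma\neq0$ and $\Psi^d_\tau(F)\neq0$.
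\end{Lemma}

{\it Proof}. By (F1), up to shift and twist,
$$(x,h_0)_*\,h_m^*A_{\tau^\vee}\ \cong\ \tau^{\boxtimes a}\boxtimes\tau^{\vee\boxtimes b}\boxtimes A_{\tau^\vee}.$$
On each component the right side is a shift of a geometrically simple perverse sheaf. So the equivariant structures of the two sides differ by a character of $S_a\times S_b$. Such a character is trivial on $\Gamma$. Interchanging the sums over $E_0$ and $E_m$ gives
$$\langle t_{L\star F},f_{\tau^\vee}\rangle\ \doteq\ t_{H(L,\tau)^\Gamma}\cdot\langle t_F,f_{\tau^\vee}\rangle .$$
By (\ref{trace}), for large $\nu$ the right side is a nonzero multiple of the trace of the pure complex $H(L,\tau)^\Gamma\otimes\Psi^d_\tau(F)$. Now use (\ref{criterion}). \qed

\bigskip
{\it Proof of the main theorem}. For an arithmetic point $\tau$ with companion $\tau'$, the pure complexes $H(K,\tau)$ and $H(K',\tau')$ have the same traces. So they have the same Euler characteristic and the same total dimension. In particular we may assume that $\sigma\in\Sigma_h(K)$ and $\sigma'\in\Sigma_h(K')$.

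We may also assume that $a$ and $b$ are even. Indeed, adding a variable and taking the external product with a skyscraper sheaf multiplies all Betti numbers by $n$.

Let $\chi$ be the Euler characteristic of $H(K,\sigma)$. It is the Euler characteristic at all points of $M_\sigma$, and likewise at all points of $M_{\sigma'}$. If $h\leq|\chi|$, both loci contain these components and there is nothing to prove. Otherwise, let $u,v>0$ be the smallest integers with $u-v=\chi$ and $u+v\geq h$. Let $\lambda$ be the rectangular partition of $s=uv$ with $u$ rows and $v$ columns.

The Schur functor of $\lambda$ kills a super vector space of dimension $(u_1|v_1)$ exactly when $u_1<u$ and $v_1<v$ [D3, cor.~1.9]. So, among graded spaces of Euler characteristic $\chi$, it is nonzero exactly on those of total dimension at least $h$. Let $V_\lambda$ be the corresponding representation of $\Gamma=S_s$, and put $L=K^{\boxtimes s}\otimes V_\lambda$. Then $H(L,\tau)^\Gamma$ is this Schur functor of $H(K,\tau)$. Since $a$ and $b$ are even, $\Gamma\subseteq S_{as}\times S_{bs}$ satisfies the hypothesis of lemma \ref{convolution}.

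By (F2), for large $d$ some stalk of $\Av^d_\sigma(W)$ has nonzero Euler characteristic. The same is then true for some simple perverse constituent $F$ of $W$. Hence
$$\Phi_\sigma(F)(-1)=\Phi_{\sigma'}(F')(-1)\neq0 .$$
By theorem \ref{spectrum}, we have $\mathcal S(F)=M_\sigma$ and $\mathcal S(F')=M_{\sigma'}$.

The pure complex $L\star F$ lives on one component $\Bun^e$. Let $P_1,\dots,P_l$ be its simple constituents which meet $U^e$. Let $\tau$ be any arithmetic point with Euler characteristic $\chi$ and $\Phi_\tau(F)\neq0$. By lemma \ref{convolution},
$$\tau\in\Sigma_h(K)\quad\Longleftrightarrow\quad\Phi_\tau(P_i)\neq0\ \text{ for some }i .$$
This applies to all arithmetic points of $M_\sigma$. It also applies to the $\ell$-adic companions of all arithmetic points of $M_{\sigma'}$, wherever they lie in $M$. Both sides of the equivalence are preserved by companions. By proposition \ref{dense}, a Frobenius stable closed set is determined by its arithmetic points. Therefore
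$$\Sigma_h(K)\cap M_\sigma=\bigcup_i\mathcal S(P_i),\qquad
\Sigma_h(K')\cap M_{\sigma'}=\bigcup_i\mathcal S(P_i').$$
By theorem \ref{spectrum} and lemma \ref{lefschetz}, both local dimensions equal
$$2N-\min_i\ \mathrm{ord}_{t=-1}\,\Phi_\sigma(P_i).$$
This proves the first assertion.

Every component of $\Sigma_h(K)$ is stable under a power of $\varphi$, and so contains an arithmetic point $\sigma$. By the above it is a component of a spectrum, or all of $M_\sigma$. Hence its dimension is even.

Finally, let $\sigma$ be an isolated point of $\Sigma_h(K)$. Then $\sigma$ is arithmetic, and it is an isolated point of some $\mathcal S(P_i)$. As $\sigma$ varies, only finitely many sheaves $P_i$ occur, because $|\chi|<h$ and $F$ must meet $U^{e_0}$. Fix one such sheaf $P$ and put $d=2N$.

By theorem \ref{spectrum}, the symmetric polynomial $\Phi_\sigma(P)$ is nonzero and divisible by $(1+t)^{2N}$. So $\Psi^d_\sigma(P)$ is nonzero in a degree $\geq d$. Let $Q_0$ be as in the proof of lemma \ref{lefschetz}. Since $pr$ has relative dimension $d$, we get $\pH^d pr_*(\sigma^{\boxtimes d}\otimes Q_0)\neq0$ on $U^{e+d}$. By [BBD, 4.2.6], the sheaf $\sigma^{\boxtimes d}\otimes Q_0$ then has a nonzero quotient pulled back from $U^{e+d}$. So $Q_0$ has a simple constituent of the form $\sigma^{\vee\boxtimes d}[d]\boxtimes Q$ on $C^d\times U^{e+d}$. As $Q_0$ has finite length there, this leaves finitely many $\sigma$. \qed

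\medskip
The corollary follows by taking $h=\dim H(K,\sigma)$ and using the second part of lemma \ref{weights}.

\bigskip
\centerline{\bf Appendix}
\bigskip

We prove proposition \ref{dense}. Let $\varpi$ be a uniformizer of $\mathfrak o$. For a ring with an automorphism $\varphi$, let $J_\nu$ be the ideal generated by all elements $\varphi^\nu(y)-y$. After enlarging $\kappa$, the Frobenius acts on the deformation ring $R$. The two arguments in the next lemma follow de Jong [dJ], Litt [Lit] and Esnault--Kerz [EK2].

\begin{Lemma}\label{fixed}
For every $\nu\geq1$, the ring $R/(\varpi,J_\nu)$ has finite length, and $(R/J_\nu)[1/\ell]$ is a finite product of fields.
\end{Lemma}

{\it Proof}. Suppose that the first ring has positive dimension. Normalizing a one-dimensional integral quotient gives a nonconstant $\varphi^\nu$-invariant determinant of $\pi$ over $\mathbb F[[t]]$, with $\mathbb F$ finite. It comes from a continuous semisimple representation over a finite extension of $\mathbb F((t))$. A power of $\varphi$ fixes the absolutely irreducible constituents. So, after finite extensions of $\kappa$ and of the coefficients, they extend to the arithmetic fundamental group.

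De Jong's conjecture, proved for $\ell\neq2$ by Gaitsgory [G2], says that such a representation has finite image on $\pi$. Then all characteristic polynomials are constant, which is a contradiction. It follows that $R/J_\nu$ is finite over $\mathfrak o$.

It remains to show that a $\varphi^\nu$-invariant determinant over the dual numbers $\Lambda[\varepsilon]$ is constant. Write its trace as $T_0+\varepsilon T_1$, and let $\sigma_i$ be the distinct constituents of $T_0$. After enlarging $\nu$, they have Weil structures of weight zero. Let $\mathcal B$ be the $\Lambda$-span of $\pi$ in $\mathcal E\otimes_R\Lambda[\varepsilon]$. This is a finite-dimensional algebra with an action of $\varphi^\nu$. Its quotient by the radical $\mathfrak r$ is $\prod_i\End(\sigma_i)$, where we identify $\sigma_i$ with its fiber at the base point. We have
$$\mathfrak r/\mathfrak r^2=\bigoplus_{i,j}\mathrm{Ext}^1_{\mathcal B}(\sigma_i,\sigma_j)^\vee\otimes\Hom(\sigma_i,\sigma_j).$$
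The Ext groups embed into $H^1(C_k,\sigma_i^\vee\otimes\sigma_j)$, which has weight one. So all weights of $\mathfrak r$ are negative, and the invariant functional $T_1$ vanishes on $\mathfrak r$.

Thus $T_1$ is a trace on $\mathcal B/\mathfrak r$, and is determined by its values on idempotents. These lift to $\mathcal B$, and the trace of an idempotent under a determinant is an integer. Hence $T_1=0$. \qed

\begin{Lemma}\label{periodic}
Let $(A,\m)$ be a complete noetherian local domain, flat over $\mathfrak o$ and with the same residue field. Let $\varphi$ be an $\mathfrak o$-automorphism such that $A/(\varpi,J_\nu)$ has finite length for all $\nu\geq1$. Then every nonzero $f\in A$ has nonzero image in $(A/J_\nu)[1/\ell]$ for some $\nu$.
\end{Lemma}

{\it Proof}. Let $\dim A=r+1$. There is a nonzero $c\in A$ such that
$$c\cdot\bigl((x_1,\dots,x_r):x_{r+1}\bigr)\subseteq(x_1,\dots,x_r)$$
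for every system of parameters $x_1,\dots,x_{r+1}$. One takes $c$ in the product of the annihilators of the local cohomology modules $H^i_\m(A)$ for $i\leq r$; see [BH, \S8.1].

Let $D=A\hat\otimes_{\mathfrak o}A$, with maximal ideal $\mathfrak n$. Let $I$ be the kernel of the multiplication $\mu\colon D\to A$, and suppose that $I$ has $s$ generators. Choose a subring $\mathfrak o[[y_1,\dots,y_r]]$ over which $A$ is finite, and put $v_i=y_i\otimes1-1\otimes y_i$. The extension of fraction fields is separable, so the $v_i$ generate $I$ after localization at the prime $I$. Hence there is $\beta_0\in D$ with
$$\beta_0I\subseteq(v_1,\dots,v_r),\qquad\delta:=\mu(\beta_0)\neq0 .$$

Choose $j$ with $cf\delta^s\notin\m^j$. Since $A/\m^j$ is finite, there is $\nu$ with $\varphi^\nu\equiv\mathrm{id}$ modulo $\m^j$. Define $\gamma\colon D\to A$ by $\gamma(x\otimes y)=x\varphi^\nu(y)$. Then $\gamma$ is surjective, $\gamma\equiv\mu$ modulo $\m^j$, and $\gamma(I)=J_\nu\subseteq\m^j$.

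By hypothesis, the ideal $\gamma(\mathfrak n^jI)=\m^jJ_\nu$ lies in no nonmaximal prime containing $\varpi$. By prime avoidance for cosets, we can therefore choose $u_i\in v_i+\mathfrak n^jI$, one after another, so that $\varpi$ and the elements $x_i=\gamma(u_i)$ form a system of parameters.

We have $\beta_0I\subseteq(u_1,\dots,u_r)+\mathfrak n^jI$. Apply the determinant trick to the module $I/(u_1,\dots,u_r)$. It gives $\beta\equiv\beta_0^s$ modulo $\mathfrak n^j$ with $\beta I\subseteq(u_1,\dots,u_r)$. Consequently
$$\gamma(\beta)J_\nu\subseteq(x_1,\dots,x_r),\qquad\gamma(\beta)\equiv\delta^s\pmod{\m^j}.$$

Suppose that $\varpi^ef\in J_\nu$ for some $e\geq1$. Then $\varpi^ef\gamma(\beta)\in(x_1,\dots,x_r)$. By the choice of $c$, we get $cf\gamma(\beta)\in(x_1,\dots,x_r)\subseteq\m^j$. So $cf\delta^s\in\m^j$, contrary to the choice of $j$. \qed

\medskip
{\it Proof of proposition \ref{dense}}. After enlarging $\kappa$ and $\mathfrak o$, we may assume that $Z$ is irreducible, and that its closure is defined by a $\varphi$-stable prime ideal of $R$ with $\mathfrak o$-flat quotient $A$. By lemma \ref{fixed}, the ring $A$ satisfies the hypothesis of lemma \ref{periodic}, and each $(A/J_\nu)[1/\ell]$ is a product of fields. So every nonzero element of $A$ takes a nonzero value at some periodic point of characteristic zero. Thus the periodic points are dense in the closure of $Z$, and hence in its open subset $Z$. \qed

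\bigskip
\centerline{\bf References}
\bigskip

{\parindent0pt\parskip4pt

[BBD] Beilinson A., Bernstein J., Deligne P., {\it Faisceaux pervers}, Ast\'erisque 100 (1982)

[BH] Bruns W., Herzog J., {\it Cohen--Macaulay rings}, Cambridge University Press (1993)

[BSS] Bhatt B., Schnell C., Scholze P., {\it Vanishing theorems for perverse sheaves on abelian varieties, revisited}, Selecta Math. 24 (2018)

[Ch] Chenevier G., {\it The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Series 414 (2014)

[CS] Roy Choudhury A., Shuddhodan K.V., {\it Artin vanishing along the $\ell$-adic tower of an abelian variety}, arXiv:2609.35404

[D1] Deligne P., {\it La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980)

[D2] Deligne P., {\it Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in SGA $4\frac12$, Lecture Notes in Math. 569 (1977)

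[D3] Deligne P., {\it Cat\'egories tensorielles}, Moscow Math. J. 2 (2002)

[dJ] de Jong A.J., {\it A conjecture on arithmetic fundamental groups}, Israel J. Math. 121 (2001)

[Dr] Drinfeld V., {\it On a conjecture of Deligne}, Moscow Math. J. 12 (2012)

[EG] Esnault H., Groechenig M., {\it Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018)

[EK1] Esnault H., Kerz M., {\it \'Etale cohomology of rank one $\ell$-adic local systems in positive characteristic}, Selecta Math. 27 (2021)

[EK2] Esnault H., Kerz M., {\it Density of arithmetic representations of function fields}, \'Epijournal G\'eom. Alg\'ebrique 6 (2022)

[FGV] Frenkel E., Gaitsgory D., Vilonen K., {\it On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002)

[G1] Gaitsgory D., {\it On a vanishing conjecture appearing in the geometric Langlands correspondence}, Ann. of Math. 160 (2004)

[G2] Gaitsgory D., {\it On de Jong's conjecture}, Israel J. Math. 157 (2007)

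[GL] Gabber O., Loeser F., {\it Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996)

[KW] Kr\"amer T., Weissauer R., {\it Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. 24 (2015)

[L] Lafforgue L., {\it Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002)

[Lau] Laumon G., {\it Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987)

[Li] Li N., {\it Mixed weight formal linearity and $\ell$-adic cohomology jump loci}, arXiv:2611.37184

[Lit] Litt D., {\it Arithmetic representations of fundamental groups, II: Finiteness}, Duke Math. J. 170 (2021)

[Ly] Lysenko S., {\it Local geometrized Rankin--Selberg method for $GL(n)$}, Duke Math. J. 111 (2002)

[Ma] Macdonald I.G., {\it Symmetric products of an algebraic curve}, Topology 1 (1962)

[MW] M{\oe}glin C., Waldspurger J.-L., {\it Spectral decomposition and Eisenstein series}, Cambridge University Press (1995)

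[T] Tran Q.-A., {\it Rank two cohomology jump loci on projective varieties}, arXiv:2610.36251

[W] Weissauer R., {\it Vanishing theorems for constructible sheaves on abelian varieties over finite fields}, Math. Ann. 365 (2016)

[WE] Wang-Erickson C., {\it Algebraic families of Galois representations and moduli spaces}, Math. Ann. 371 (2018)

[Z] Zheng W., {\it Companions on Artin stacks}, Math. Z. 292 (2019)

}

\end{document}
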